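# The sharp integrability threshold for flows and rough transport equations regularized by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst index $H<1/2$, let $b\in L^q_tL^p_x$ with $p,q\in[1,\infty]$, and put
$$\Theta=\Theta(p,q)=\frac{Hd}{p}+\max\Big\{\frac1q,\ \frac{1-Hd}{2}\Big\}.$$
If $\Theta<1-H$, we prove that $dX=b_t(X)\,dt+dB$ has path-by-path unique solutions forming a flow of $C^1$ diffeomorphisms, and that the associated rough transport and continuity equations are well posed. For $p=1$ the drift may be a measure. If $\Theta>1-H$, the statement about flows fails in every dimension, and for $d\ge2$ pathwise uniqueness fails. In particular, scaling subcriticality does not imply strong well-posedness.

## 1. Introduction

Throughout, $H\in(0,1/2)$ and time runs over $[0,1]$. We study
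$$\partial_tu+b\cdot\nabla u+cu+\nabla u\cdot\dot B=0,\tag{T}$$
$$\partial_t\mu+\operatorname{div}(b\mu)+\nabla\mu\cdot\dot B=0,\tag{C}$$
and their characteristics
$$X_t=x+\int_s^tb_r(X_r)\,dr+B_t-B_s.\tag{E}$$

### 1.1 Known results

Nilssen [N] takes $b\in L^1_xL^\infty_t\cap L^\infty$ and proves existence for (C) when $H<1/(4d+2)$. When $c$ is a first derivative of a function in $L^1_xL^\infty_t$ and $H<1/(d+2)$, he constructs a "local time solution" of (T) by the formula of characteristics. He leaves open whether it satisfies (T) in general. Other results on (T) and (C) are in [Ca, AMP, GGu, GGe].

The widest known ranges of $(p,q)$ concern (E). Scaling suggests the condition
$$\frac{Hd}p+\frac1q<1-H.\tag{1}$$

* Galeati and Gerencsér [GGe], extending [CG, L], prove path-by-path uniqueness and construct a flow of diffeomorphisms when $\frac{Hd}p+\frac1{\min(q,2)}<1-H$. They conjecture that (1) suffices for strong well-posedness.
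* Butkovsky, Lê and Matsuda [BLMa] prove strong existence and path-by-path uniqueness, and construct a Hölder semiflow. They assume (1), $p\ge2Hd$, and
$$\frac{Hd}p<\frac{1/p-1/q}{1/p-1/2}\Big(\frac12-H\Big)\quad\text{if }p\le\frac1{1-H}\text{ and }q>2.\tag{2}$$
They ask whether (2) can be weakened to $\frac{Hd}p+H<\frac12+\frac{Hd}2$.
* Gu and Yu [GY] prove strong existence under (1) for $2\le p,q<\infty$, and leave uniqueness open.
* For finite measures, weak existence holds when $H<1/(d+1)$ [BLMy]. The uniqueness theory of [CG, GGe] covers $H<1/(2d+2)$, and more is known when $d=1$ [BLMy, BM].
* Hess-Childs and Rowan [HR] disprove pathwise uniqueness for drifts in $L^\infty_tC^\alpha_x$, $\alpha<1-1/(2H)$, when $H\ge1/2$. For $H<1/2$ they prove instability in these spaces of distributions.

### 1.2 Results

Let $\mathcal C^j=C([0,1];C^j(\mathbb R^d))$, with seminorms $\|G\|_{j,K}=\sup_t\|G_t\|_{C^j(K)}$ for compact $K$. No growth condition is imposed. Fix an even probability density $\chi\in C_c^\infty(\mathbb R^d)$, set $\chi_n=2^{nd}\chi(2^n\cdot)$, and write $f^n=\chi_n*f$. Let $\phi^n_t(x)$ solve (E) with $s=0$ and drift $b^n$, and let $\psi^n_t=(\phi^n_t)^{-1}$.

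**Hypothesis (H).** $\Theta<1-H$, and either $b$ is a Borel function in $L^q_tL^p_x$, or $p=1$ and $b_t$ is a measurable family of $\mathbb R^d$-valued measures with $|b_t|(\mathbb R^d)\in L^q(0,1)$.

If $b$ is a function, a *solution* of (E) is any continuous path with $\int_s^1|b_r(X_r)|dr<\infty$ that satisfies (E). If $b$ is a measure, it is a continuous path such that $X-B$ has finite variation and (E) holds with the integral read as $\lim_n\int_s^tb^n_r(X_r)dr$. Adaptedness is not required.

**Theorem 1.** Assume (H). Almost surely:

1. $\phi^n\to\phi$ and $\psi^n\to\psi$ in $\mathcal C^1$, and each $\phi_t$ is a diffeomorphism with inverse $\psi_t$.
2. For all $(s,x)$, the path $t\mapsto\phi_t(\psi_s(x))$ is the unique solution of (E).

The flow $\phi$ is adapted to $B$, and $\sup_x\mathbb E\sup_t|\nabla\phi_t(x)|^m<\infty$ for all $m<\infty$.

To describe the potentials $c$, call $(p,q,\kappa)$ *admissible* if $\kappa>0$ and
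$$\frac{Hd}p+\frac1q+\kappa H<1,\qquad Hd\Big(\frac1p-\frac12\Big)_++\kappa H<\frac12.\tag{3}$$
Thus $(p,q,1)$ is admissible exactly when $\Theta<1-H$. Let $\|f\|_{p,q,\kappa}$ be the norm of $L^q([0,1];\mathcal B^{-\kappa}_{p,\infty})$, where $\mathcal B$ denotes a Besov space. For $j\in\{0,1\}$, write $f\in\mathcal A_j$ if
$$\|f\|_{p,q,\alpha}<\infty\quad\text{for some }p,q\text{ and }\alpha>0\text{ with }(p,q,\alpha+j)\text{ admissible}.$$
The exponents may depend on $f$. Since (3) is an open condition, (H) implies $b,|b|\in\mathcal A_1$. Also, $b\in\mathcal A_1$ implies $\operatorname{div}b\in\mathcal A_0$.

A time-dependent distribution $F$ has *order $k$* if for each ball $K$ there is $n_K\in L^1(0,1)$ with $|\langle F_t,\zeta\rangle|\le n_K(t)\|\zeta\|_{C^k}$ for $\zeta\in C_c^\infty(K)$. The rough path meaning of (T) and (C) is given in Section 5.

**Theorem 2.** Assume (H) and let $c\in\mathcal A_0$. Almost surely, the following hold for all initial data.

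1. The functions $\int_0^tc^n_r(\phi^n_r(x))dr$ converge in $\mathcal C^0$ to a limit $L_t[c](x)$. For continuous $u_0$, the solutions by characteristics of the mollified equations converge in $\mathcal C^0$ to
$$u_t=\big(u_0e^{-L_t[c]}\big)\circ\psi_t.$$
2. If $c\in\mathcal A_1$ has order one and $u_0\in C^1$, then $u$ is the unique solution of (T) in $\mathcal C^1$.
3. For every continuous initial density, (C) has a unique solution in $\mathcal C^0$.
4. If $b$ is a function and $\mu_0$ is a finite signed measure, then $(\phi_t)_\#\mu_0$ solves (C). If $\mu_0\ge0$, it is the only narrowly continuous nonnegative solution with $\int_0^1\!\int\frac{|b_t(x)|}{1+|x|}\mu_t(dx)dt<\infty$.

**Theorem 3.** Suppose $\Theta>1-H$. There is a compactly supported $b\in L^q_tL^p_x$, bounded together with each spatial derivative on every $[\epsilon,1]\times\mathbb R^d$, with the following property.

1. If $d\ge2$, or if $\frac{Hd}p+\frac1q>1-H$, pathwise uniqueness fails. There are two weak solutions $X,Y$ on one filtered probability space, with the same noise and $X_0=Y_0=0$, such that almost surely $X_t\ne Y_t$ for all $t>0$.
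2. In the remaining case, where $d=1$, almost surely no family of diffeomorphisms $\phi\in\mathcal C^1$ solves (E) with $s=0$.

**What is new.** Theorem 1 removes the condition $p\ge2Hd$ of [BLMa], answers their question about (2), admits measures, and replaces their Hölder semiflow by a flow of diffeomorphisms. It also gives uniqueness in the whole range of [GY].

Theorem 3 shows that the threshold is sharp and disproves the conjecture of [GGe] in the range $H<1/2$. For example, for $b\in L^\infty_tL^1_x$ the threshold is $H=1/(d+2)$. Scaling predicts $1/(d+1)$, and for $d\ge3$ uniqueness was known for $H\le1/(2d)$.

Theorem 2 covers Nilssen's drifts for every $H<1/2$ and adds uniqueness. Part 2 applies to $c=\operatorname{div}Q$ if $Q$ is bounded and $H<1/4$, or if $Q\in L^\infty_tL^1_x$ and $H<1/(d+4)$. Both ranges contain $H<1/(4d+2)$, and in both his local time solution does solve (T).

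We do not treat the boundary $\Theta=1-H$, nor decide pathwise uniqueness in case 2 of Theorem 3. Our counterexamples depend on time.

**Method and credit.** Treating the linearized equation as a Young equation follows [L, GGe, BLMa]. That $\int\nabla b(B)\,dr$ has finite $\rho$-variation for some $\rho<2$ in the relevant range was found in [BLMa]. We give a direct second-moment proof.

The main new step is Proposition 6. It avoids a uniform Novikov bound by restarting the change of measure at stopping times and absorbing the past into a translation of the drift. The stopping times are those of [CLL], and Girsanov's theorem is paired with Pinsker's inequality as in [BM]. Section 4 uses ideas from [D, CG, S]. The main counterexample adapts the random alternating-direction scheme of [HR], using sparse bumps at random positions.

## 2. Estimates for the noise

The events in Theorems 1 and 2 will be defined by measurable functionals of $B$, so we may use the Mandelbrot–Van Ness representation
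$$B=\bar B+R,\qquad R_t=c_H\int_0^t(t-u)^{H-1/2}dW_u.$$
Here $W$ is a Brownian motion and $\bar B$ is a continuous Gaussian process independent of $W$. Let $\mathcal F_t$ be the usual filtration generated by $\bar B$ and $W|_{[0,t]}$.

Fields are extended by zero to $t>1$. A field with time exponent $q$ is *regular* if it lies in $L^q_tC^k_b$ for all $k$. We use standard facts on Besov spaces from [BCD]. The $\rho$-variation of $A$ on $I$ is denoted $[A]_{\rho;I}$, and $I=[0,1]$ is omitted. Put
$$a=Hd/p,\qquad \nu=Hd(2/p-1)_+\le2a.$$

**Lemma 4.** Let $\kappa>0$, $0<r<r'\le\min(2r,1)$ and $\tau=r'-r$. For $f,g\in C_b^\infty$ and $y,y'\in\mathbb R^d$,
$$|\mathbb E f(y+R_r)g(y'+R_{r'})|\lesssim r^{\nu-2a}\tau^{-\nu-2\kappa H}\|f\|_{\mathcal B^{-\kappa}_{p,\infty}}\|g\|_{\mathcal B^{-\kappa}_{p,\infty}}.$$

*Proof.* By translation invariance of the norms, take $y=y'=0$. Write $R_{r'}=\lambda R_r+Z$ with $Z$ independent of $R_r$. Since $r'\le2r$,
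$$\lambda=\frac{\int_0^r(r'-u)^{H-1/2}(r-u)^{H-1/2}du}{\int_0^r(r-u)^{2H-1}du}\in[\lambda_0,1],\qquad\lambda_0=\lambda_0(H)>0.$$
The coordinates of $R_r$ have variance $v\asymp r^{2H}$. Those of $Z$ have variance $v'\asymp\tau^{2H}$, because coordinatewise
$$\operatorname{Var}(R_{r'}\mid\mathcal F_r)\le v'\le\operatorname{Var}(R_{r'}-R_r)\le\tau^{2H}.$$

Let $\Gamma_v$ be the centered Gaussian density of variance $v$. The joint density is $P(x,z)=\Gamma_v(x)\Gamma_{v'}(z-\lambda x)$. As $\tau\le r$,
$$|\nabla_x^i\nabla_z^jP|\lesssim\tau^{-(i+j)H}\bar P,\qquad\bar P=\Gamma_{2v}(x)\Gamma_{2v'}(z-\lambda x).\tag{4}$$
Moreover
$$\iint|f(x)||g(z)|\bar P\,dx\,dz=\int\Gamma_{2v}(x)|f(x)|\,(\Gamma_{2v'}*|g|)(\lambda x)\,dx\lesssim r^{\nu-2a}\tau^{-\nu}\|f\|_p\|g\|_p.\tag{5}$$
For $p\ge2$, this is Hölder's inequality with $\|\Gamma_{2v}\|_{(p/2)'}\lesssim r^{-2a}$. For $p<2$, use $\|\Gamma_{2v}\|_\infty\lesssim r^{-Hd}=r^{\nu-2a}$ and $\|\Gamma_{2v'}*|g|\|_{p'}\lesssim\tau^{-\nu}\|g\|_p$.

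Fix an integer $k>\kappa/2$. Splitting the Littlewood–Paley series at frequency $\tau^{-H}$ gives $f_0,f_1\in C_b^\infty$ with
$$f=f_0+\tau^{2kH}\Delta^kf_1,\qquad\|f_0\|_p+\|f_1\|_p\lesssim\tau^{-\kappa H}\|f\|_{\mathcal B^{-\kappa}_{p,\infty}}.$$
Split $g$ in the same way, move the Laplacians onto $P$, and apply (4) and (5). ∎

**Lemma 5.** Let $(p,q,\kappa)$ be admissible and put $\varepsilon=1-a-1/q-\kappa H>0$. For all $\rho<2$ close enough to $2$, the following holds uniformly over regular $f$, deterministic continuous paths $g$, and $h\le1$. With $F_r=f_r(g_r+R_r)$ and $A_t=\int_0^tF_rdr$,
$$\mathbb E[A]_{\rho;[0,h]}^2\lesssim h^{2\varepsilon}\|f\|_{p,q,\kappa}^2.\tag{6}$$
If $\kappa>1$, then also
$$\mathbb E\int_0^h\Big|\int_0^t(t-r)^{-1/2-H}F_r\,dr\Big|^2dt\lesssim h^{2\varepsilon}\|f\|_{p,q,\kappa-1}^2.\tag{7}$$

*Proof.* Let $\bar q=\min(q,2)$ and $\beta=2-2/\bar q-\nu-2\kappa H$. Then $\beta>0$. For $q\ge2$ this is the second inequality in (3). For $q<2$ it follows from the first, since $\nu\le2a$.

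Fix a block $J=[\ell,2\ell]\subset[0,1]$, and let $\mathcal D_i$ be its partition into $2^i$ equal intervals. For $0\le n\in L^q$, Young's convolution inequality and then Hölder's inequality give
$$\begin{aligned}\sum_{I\in\mathcal D_i}\ell^{\nu-2a}\iint_{I^2}\frac{n(r)n(r')}{|r-r'|^{\nu+2\kappa H}}\,dr\,dr'&\lesssim\ell^{\nu-2a}(2^{-i}\ell)^\beta\sum_{I\in\mathcal D_i}\|n\|_{L^{\bar q}(I)}^2\\&\le2^{-i\beta}\ell^{2\varepsilon}\|n\|_{L^q}^2.\end{aligned}\tag{8}$$

Write $A_I$ for the increment over $I$. Lemma 4 and (8) yield
$$\mathbb E\sum_{I\in\mathcal D_i}|A_I|^2\lesssim2^{-i\beta}\ell^{2\varepsilon}\|f\|^2_{p,q,\kappa}.$$
An interval with dyadic endpoints is a union of non-overlapping dyadic intervals, at most two from each generation. By Minkowski's inequality and continuity of $A$,
$$[A]_{\rho;J}\le2\sum_i\Big(\sum_{I\in\mathcal D_i}|A_I|^\rho\Big)^{1/\rho}\le2\sum_i2^{i(1/\rho-1/2)}\Big(\sum_{I\in\mathcal D_i}|A_I|^2\Big)^{1/2}.$$
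If $1/\rho-1/2<\beta/2$, the $L^2(\Omega)$ norm of this is $\lesssim\ell^\varepsilon\|f\|_{p,q,\kappa}$. Summing over the blocks with $\ell=2^{-j}h$, $j\ge1$, proves (6).

For (7), let $v^J_t=\int_{J\cap[0,t]}(t-r)^{-1/2-H}F_rdr$. Since $0<H<1/2$, for $r<r'$ we have
$$\int_{r'}^\infty(t-r)^{-1/2-H}(t-r')^{-1/2-H}dt=C(r'-r)^{-2H}.$$
Therefore
$$\int_0^\infty|v^J_t|^2dt=C\iint_{J^2}|r-r'|^{-2H}F_r\cdot F_{r'}\,dr\,dr'.$$
The double integral converges absolutely because $F\in L^q$ and $1/q<1-H$. By Lemma 4 with $\kappa-1$, and (8) with $i=0$, its expectation is $\lesssim\ell^{2\varepsilon}\|f\|^2_{p,q,\kappa-1}$. Now sum the $v^J$ in $L^2(\Omega\times[0,h])$. ∎

## 3. Construction of the flow

Put $|F|_{\rho;I}=\sup_I|F|+[F]_{\rho;I}$ and $\|F\|_{(m)}=(\mathbb E|F|_\rho^m)^{1/m}$. We have $|FG|_\rho\lesssim|F|_\rho|G|_\rho$. For $\rho<2$, Young's inequality states that
$$\Big|\int_{\min I}^\cdot F\,dA\Big|_{\rho;I}\le C_\rho|F|_{\rho;I}[A]_{\rho;I}.\tag{9}$$
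Each argument below involves finitely many admissible triples, and we fix one $\rho<2$ that works for all of them.

**Proposition 6.** Let $(p,q,1+\alpha)$, with $\alpha>0$, and $(\tilde p,\tilde q,\kappa)$ be admissible. Let $b,f$ be regular, with $\|b\|_{p,q,\alpha}\le M$. Let $X$ solve (E) with $s=0$, and set $J=\nabla_xX$ and $A^f_t=\int_0^tf_r(X_r)dr$. Then, for all $m<\infty$,
$$\|A^f\|_{(m)}\le C\|f\|_{\tilde p,\tilde q,\kappa},\qquad\|J\|_{(m)}+\|J^{-1}\|_{(m)}\le C.$$
The constant depends only on $M,m,H,d$ and the exponents.

*Proof.* Suppose first that $\|f\|_{\tilde p,\tilde q,\kappa}\le M'$, and fix $\delta>0$.

*Step 1: a short interval.* Let $g$ be a deterministic continuous path and let $Y$ solve
$$Y_t=g_t+R_t+\int_0^tb_r(Y_r)dr.$$
Set $v_t=c'_H\int_0^t(t-r)^{-1/2-H}b_r(Y_r)dr$. By the beta integral, $c_H'$ can be chosen so that
$$c_H\int_0^t(t-u)^{H-1/2}v_u\,du=\int_0^tb_r(Y_r)dr.$$
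Since $b\in L^q_tL^\infty_x$ and $1/q<1-H$, the norm $\|v\|_{L^2(0,1)}$ has a deterministic bound. We use this bound only to justify Girsanov's theorem.

Let $d\mathbb Q=\exp(-\int_0^hv\,dW-\frac12\int_0^h|v|^2dt)\,d\mathbb P$. Under $\mathbb Q$, the process $W+\int_0^\cdot v$ is a Brownian motion on $[0,h]$, so $Y|_{[0,h]}$ has the law of $g+R$. The relative entropy of $\mathbb Q$ with respect to $\mathbb P$ is $\frac12\mathbb E_{\mathbb Q}\int_0^h|v|^2dt$. By (7), this is at most $Ch^{2\varepsilon}M^2$ for some $\varepsilon>0$. Pinsker's inequality gives $\|\mathbb P-\mathbb Q\|_{TV}\le Ch^\varepsilon$. Applying (6) under $\mathbb Q$, and decreasing $\varepsilon$ if needed, we obtain
$$\mathbb P\Big(\Big[\int_0^\cdot f_r(Y_r)dr\Big]_{\rho;[0,h]}\ge\delta\Big)\le Ch^\varepsilon.\tag{10}$$
Here $C=C(M,M',\delta)$ does not depend on $g$.

*Step 2: restarting.* Let $\sigma\le1$ be a stopping time. Define $R^\sigma$ like $R$, using the Brownian motion $W_{\sigma+\cdot}-W_\sigma$, which is independent of $\mathcal F_\sigma$. Integration by parts expresses $R$ as a pathwise linear convolution of $W$. Splitting $W$ at $\sigma$ therefore shows that $B_{\sigma+\cdot}-R^\sigma$ is an $\mathcal F_\sigma$-measurable continuous path. Hence
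$$X_{\sigma+t}=g_t+R^\sigma_t+\int_0^tb_{\sigma+r}(X_{\sigma+r})dr,$$
with $g$ continuous and $\mathcal F_\sigma$-measurable. Time shifts do not increase the norms of $b$ and $f$, so (10) gives
$$\mathbb P\big([A^f]_{\rho;[\sigma,\sigma+h]}\ge\delta\mid\mathcal F_\sigma\big)\le Ch^\varepsilon.$$

*Step 3: counting.* Let $\sigma_0=0$ and
$$\sigma_{k+1}=\inf\{t>\sigma_k:[A^f]_{\rho;[\sigma_k,t]}\ge\delta\}.$$
Each $\sigma_k$ is either at most $1$ or infinite. Let $N=\max\{k:\sigma_k\le1\}$. On $\{\sigma_k\le1\}$, for $\Lambda>0$,
$$\mathbb E\big[e^{-\Lambda(\sigma_{k+1}-\sigma_k)}\mid\mathcal F_{\sigma_k}\big]\le Ch^\varepsilon+e^{-\Lambda h}=:\theta.$$
Thus $\mathbb P(N\ge k)\le e^\Lambda\mathbb Ee^{-\Lambda\sigma_k}\le e^\Lambda\theta^k$. Choosing first $h$ and then $\Lambda$ makes $\theta$ arbitrarily small. So every exponential moment of $N$ is bounded in terms of $M,M',\delta$.

Since $[A^f]_\rho\le\delta(N+1)$, the first claim follows by homogeneity in $f$.

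For the second, take $f=\nabla b$, which satisfies $\|f\|_{p,q,1+\alpha}\lesssim M$, and take $\delta=1/(2C_\rho)$. We have $dJ=dA^fJ$ and $d(J^{-1})=-J^{-1}dA^f$. On $I=[\sigma_k,\sigma_{k+1}\wedge1]$, (9) gives $|J|_{\rho;I}\le2|J_{\sigma_k}|$, and likewise for $J^{-1}$. Hence $|J|_\rho+|J^{-1}|_\rho\lesssim2^N$. ∎

**Proposition 7.** Let $b\in\mathcal A_1$ with exponents $(p,q,\alpha)$, and let $f\in\mathcal A_j$ with exponents $(\tilde p,\tilde q,\tilde\alpha)$. Put
$$L^n_t[f](x)=\int_0^tf^n_r(\phi^n_r(x))\,dr.$$
For all $m<\infty$, uniformly over unit cubes $K$,
$$\Big\|\,\|L^0[f]\|_{j,K}+\sum_n\|L^{n+1}[f]-L^n[f]\|_{j,K}\Big\|_{L^m(\Omega)}\lesssim\|f\|_{\tilde p,\tilde q,\tilde\alpha}.\tag{11}$$
Consequently, almost surely $L^n[f]$ converges in $\mathcal C^j$ to a limit $L[f]$, and
$$\sup_{n,t}|L^n_t[f](x)|\le C(\omega)(1+|x|)^{1/2}.\tag{12}$$

*Proof.* Normalize $\|f\|_{\tilde p,\tilde q,\tilde\alpha}=1$. Choose $\eta\in(0,1)$ so that $(p,q,\alpha+1+\eta)$ and $(\tilde p,\tilde q,\kappa)$ are admissible, where $\kappa=\tilde\alpha+j+\eta$. Since $\chi$ is even, the standard mollifier estimates give
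$$\|f^{n+1}-f^n\|_{\tilde p,\tilde q,\kappa}\lesssim2^{-n(j+\eta)},\qquad\|\nabla^if^n\|_{\tilde p,\tilde q,\kappa}\lesssim2^{n(i-j-\eta)_+}.\tag{13}$$
The same estimates hold for $b$, with its own exponents and $j=1$.

For $\theta\in[0,1]$, let $X^\theta$ be the solution with drift $(1-\theta)b^n+\theta b^{n+1}$. Proposition 6 applies to it uniformly in $n,\theta,x$. With $J$ and $A$ computed along $X^\theta$, variation of constants gives
$$\partial_\theta X^\theta_t=J_t\int_0^tJ_r^{-1}dA_r^{b^{n+1}-b^n}.$$
At $\theta=0$ it also gives
$$\nabla^2\phi^n_t=J_t\int_0^tJ_r^{-1}dA_r^{\nabla^2b^n}(J_r,J_r).$$
By (9), (13), Proposition 6 and Hölder's inequality, for all $m$,
$$\|\partial_\theta X^\theta\|_{(m)}\lesssim2^{-n(1+\eta)},\qquad\|\nabla^2\phi^n\|_{(m)}\lesssim2^{n(1-\eta)}.$$

Let $G=L^{n+1}[f]-L^n[f]$. Then
$$G_t=\int_0^t(f^{n+1}-f^n)_r(\phi_r^{n+1})\,dr+\int_0^1\!\!\int_0^t\nabla f^n_r(X^\theta_r)\,\partial_\theta X^\theta_r\,dr\,d\theta.$$
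The inner integral in the last term is a Young integral against $A^{\nabla f^n}$. The same tools therefore give
$$\|G(x)\|_{(m)}\lesssim2^{-n(j+\eta)}+2^{n(1-j-\eta)_+}2^{-n(1+\eta)}\lesssim2^{-n(j+\eta)}.$$
Along $\phi^n$ we have
$$\nabla L^n[f]=\int dA^{\nabla f^n}J,\qquad\nabla^2L^n[f]=\int dA^{\nabla^2f^n}(J,J)+\int dA^{\nabla f^n}\nabla^2\phi^n.$$
Using the first identity if $j=0$ and the second if $j=1$, we get $\|\nabla^{j+1}G(x)\|_{(m)}\lesssim2^{n(1-\eta)}$.

For $m>d$, the Sobolev inequality on subcubes of side $2^{-n}$ gives
$$\|G_t\|_{C^j(K)}\lesssim2^{n(j+d/m)}\Big(\|G_t\|_{L^m(K)}+2^{-n(j+1)}\|\nabla^{j+1}G_t\|_{L^m(K)}\Big).$$
So the $L^m(\Omega)$ norm of $\|G\|_{j,K}$ is $\lesssim2^{-n(\eta-d/m)}$. This is summable for $m>d/\eta$. The term $L^0[f]$ has a deterministic bound, and (11) follows.

Finally, let $\Xi_z$ be the random variable in (11) for $K=z+[0,1]^d$. For $m>2d$, the sum $\sum_{z\in\mathbb Z^d}(1+|z|)^{-m/2}\Xi_z^m$ has finite expectation. This gives (12). ∎

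**Proof of Theorem 1, part 1.** This part uses only $b\in\mathcal A_1$, so it also holds for such distributional drifts.

We have $\phi^n_t(x)=x+B_t+L^n_t[b](x)$. Proposition 7 gives convergence in $\mathcal C^1$, adaptedness and the moment bound. Liouville's formula passes to the limit and gives
$$\det\nabla\phi_t=\exp L_t[\operatorname{div}b]>0.$$
By (12), $|\phi^n_t(x)|\to\infty$ as $|x|\to\infty$, uniformly in $n,t$. Thus $\phi_t$ is a proper local diffeomorphism of $\mathbb R^d$, hence a diffeomorphism by Hadamard's theorem.

If $(t_n,x_n)\to(t,x)$, the sequence $\psi^n_{t_n}(x_n)$ is bounded, and each limit point $y$ satisfies $\phi_t(y)=x$. Hence $\psi^n\to\psi$ in $\mathcal C^0$. The identity $\nabla\psi^n=(\nabla\phi^n)^{-1}\circ\psi^n$ gives convergence in $\mathcal C^1$. ∎

## 4. Path-by-path uniqueness

Write $T[f]$ for $L[f]$ when the drift is zero. For regular $f$ this is $T_t[f](x)=\int_0^tf_r(x+B_r)dr$. Let $\mathcal V$ be the set of continuous paths of finite variation. For regular $f$ and $\theta\in\mathcal V$, the chain rule gives
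$$\int_0^tf_r(\theta_r+B_r)dr=T_t[f](\theta_t)-\int_0^t\nabla T_r[f](\theta_r)\,d\theta_r.\tag{14}$$
If $\theta$ takes values in $K$, the right side is bounded by $\|T[f]\|_{1,K}(1+[\theta]_1)$.

**Lemma 8.** Assume (H). Almost surely, the following hold for all $\theta\in\mathcal V$.

(a) The paths $I^n(\theta)=\int_0^\cdot b^n_r(\theta_r+B_r)dr$ have uniformly bounded variation and converge uniformly to
$$I_t(\theta)=T_t[b](\theta_t)-\int_0^t\nabla T_r[b](\theta_r)\,d\theta_r.$$

(b) If $b$ is a function, then $r\mapsto b_r(\theta_r+B_r)$ is integrable and its integral is $I(\theta)$.

*Proof.* By Proposition 7, $T[b^n]$ and $T[\chi_n*|b|]$ converge in $\mathcal C^1$. Since $|b^n|\le\chi_n*|b|$, part (a) follows from (14).

For (b), choose finite $p_0\le p$ and $q_0\le q$ with $\Theta(p_0,q_0)<1-H$. Choose $n_k\to\infty$ so that $F_k=|b^{n_k}-b|1_{\{|x|\le k\}}$ has $L^{q_0}_tL^{p_0}_x$ norm at most $2^{-k}$.

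Write $\sum_kF_k=\sum_ia_i1_{E_i}$, with $a_i>0$ and bounded Borel sets $E_i$. Choose open sets $U_i\supset E_i$ with $a_i\|1_{U_i\setminus E_i}\|_{L^{q_0}L^{p_0}}\le2^{-i}$. Then $G=\sum_ia_i1_{U_i}$ lies in $L^{q_0}_tL^{p_0}_x$ and dominates $\sum_kF_k$ everywhere. It is also the increasing pointwise limit of nonnegative, smooth, compactly supported functions $G_l$.

By (11) and Fatou's lemma, almost surely $\liminf_l\|T[G_l]\|_{1,K}<\infty$ for every compact $K$. By (14) and monotone convergence, $\int_0^1G_r(\theta_r+B_r)dr<\infty$ for all $\theta\in\mathcal V$. Hence
$$\int_0^1|b^{n_k}_r-b_r|(\theta_r+B_r)\,dr\to0,$$
which proves (b). ∎

As a distribution, $T_t[b]=\int_0^tb_r(\cdot+B_r)dr$. So $I(\theta)$ does not depend on the mollifier.

**Proof of Theorem 1, part 2.** By Lemma 8, $X$ solves (E) exactly when $\theta=X-B$, extended as a constant on $[0,s]$, belongs to $\mathcal V$, $X_s=x$, and $\theta-I(\theta)$ is constant on $[s,1]$.

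*Existence.* Fix $y$ and let $\theta^n=\phi^n(y)-B$. These paths converge uniformly to $\theta=\phi(y)-B$. By (12),
$$\sup_n[\theta^n]_1\le\sup_nL^n_1[|b|](y)\le C(\omega)(1+|y|)^{1/2}.\tag{15}$$
Thus $\theta\in\mathcal V$. Apply (14) to $b^n$ and $\theta^n$. Uniform convergence with bounded variations allows passage to the limit in the Stieltjes integral, and we get $\theta=y+I(\theta)$. Now take $y=\psi_s(x)$.

*Uniqueness.* Let $X=\theta+B$ be any solution. The function $\Psi^n_t(z)=\psi^n_t(z+B_t)$ satisfies $\partial_t\Psi^n_t(z)=-\nabla\Psi^n_t(z)\,b^n_t(z+B_t)$. By the chain rule,
$$\psi^n_t(X_t)-\psi^n_s(x)=\int_s^t\nabla\psi^n_r(X_r)\,d\big(I(\theta)-I^n(\theta)\big)_r.$$
The integrands converge uniformly to a continuous function. The integrators tend uniformly to zero and have uniformly bounded variation. So the right side tends to zero, and $\psi_t(X_t)=\psi_s(x)$. ∎

## 5. The transport and continuity equations

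Both equations have the form $\partial_tu+F+\nabla u\cdot\dot B=0$, with $F=b\cdot\nabla u+cu$ or $F=\operatorname{div}(bu)$. In parts 2–4 of Theorem 2, $F$ is well defined and has order one, and $u_t$ has locally finite mass uniformly in $t$.

Put $\bar k=\lfloor1/H\rfloor$, $B_{st}=B_t-B_s$, and
$$\mathcal R_{st}(\zeta)=\langle u_t-u_s,\zeta\rangle+\int_s^t\langle F_r,\zeta\rangle dr-\sum_{k=1}^{\bar k}\frac1{k!}\langle u_s,\nabla^k\zeta\rangle B_{st}^{\otimes k}.$$
In the spirit of [BG], we call $u$ a *solution* if, for every ball $K$,
$$\sum_{[s,t]\in\mathcal P}\sup\big\{|\mathcal R_{st}(\zeta)|:\zeta\in C_c^\infty(K),\ \|\zeta\|_{C^{\bar k+1}}\le1\big\}\longrightarrow0$$
as the mesh of the partition $\mathcal P$ tends to zero.

The $k$-th level of any geometric rough path over $B$ has symmetric part $B_{st}^{\otimes k}/k!$. Summing $\mathcal R_{st}(\zeta)$ therefore gives the integral identity of [N], with the rough integral equal to the limit of its compensated Riemann sums.

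**Lemma 9.** Write $\tilde u_t=u_t(\cdot+B_t)$, and similarly for $F$. Then $u$ is a solution if and only if, for all $s<t$ and $\zeta\in C_c^\infty$,
$$D_{st}(\zeta):=\langle\tilde u_t-\tilde u_s,\zeta\rangle+\int_s^t\langle\tilde F_r,\zeta\rangle dr=0.$$

*Proof.* For $\zeta$ supported in a fixed ball, Taylor's formula gives, with a larger ball $K$,
$$|D_{st}(\zeta)-\mathcal R_{st}(\zeta(\cdot-B_t))|\lesssim\|\zeta\|_{C^{\bar k+1}}\Big(|B_{st}|^{\bar k+1}+\sup_{r\in[s,t]}|B_{rt}|\int_s^tn_K\Big).\tag{16}$$
Since $(\bar k+1)H>1$, the sum of the bracket over a partition tends to zero with the mesh. So $D=0$ implies that $u$ is a solution. The converse follows because $D_{st}$ is additive over intervals. ∎

If $n_K$ is bounded, as it is for Nilssen's coefficients, then (16) applied to the derivatives of $\zeta$ also shows that $\langle u,\nabla\zeta\rangle$ is a controlled path in the Hölder sense of [N].

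**Lemma 10.** Let $k,l\in\{0,1\}$, $u\in\mathcal C^k$ and $z\in\mathcal C^l$. If $\partial_tu$ has order $l$ and $\partial_tz$ has order $k$, then $\partial_t(uz)=z\,\partial_tu+u\,\partial_tz$.

*Proof.* The spatial mollifications are absolutely continuous in time, so
$$\langle u^nz^n,\zeta\rangle\Big|_s^t=\int_s^t\Big(\langle\partial_ru,\chi_n*(z^n\zeta)\rangle+\langle\partial_rz,\chi_n*(u^n\zeta)\rangle\Big)dr.$$
The two test functions converge in $C^l$ and $C^k$ respectively, uniformly in $r$. Let $n\to\infty$. ∎

**Proof of Theorem 2.** *Part 1.* The solutions of the mollified equations are $u_{n,t}=(u_0e^{-L^n_t[c]})\circ\psi^n_t$. They converge by Theorem 1 and Proposition 7.

By (11), $L[c]$ is linear and continuous in $c$, and it equals $\int_0^\cdot c_r(\phi_r)dr$ for regular $c$. It therefore agrees with the functional that Nilssen obtains by smooth approximation of $c$.

For the remaining parts, Lemma 9 lets us translate all fields by $B_t$ and drop the noise term. We omit the tildes.

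*Existence in parts 2 and 3.* Under the assumptions of part 2, $u_n\to u$ in $\mathcal C^1$. Since $b$ has order zero and $c$ has order one,
$$\langle b^n\cdot\nabla u_n+c^nu_n,\zeta\rangle=\langle b,\chi_n*(\zeta\nabla u_n)\rangle+\langle c,\chi_n*(\zeta u_n)\rangle$$
converges in $L^1(0,1)$ to $\langle b\cdot\nabla u+cu,\zeta\rangle$. So $u$ solves (T).

For part 3, apply part 1 with $c=\operatorname{div}b$. The solutions $\mu_n$ of the mollified continuity equations converge in $\mathcal C^0$ to
$$\mu_t=\big(\mu_0e^{-L_t[\operatorname{div}b]}\big)\circ\psi_t.\tag{17}$$
Also $\langle b^n,\mu_n\nabla\zeta\rangle\to\langle b,\mu\nabla\zeta\rangle$ in $L^1(0,1)$. So $\mu$ solves (C).

*Uniqueness in parts 2 and 3.* Let $w\in\mathcal C^1$ solve (T) with $c=0$, and let $\mu\in\mathcal C^0$ solve (C). Then $\partial_tw$ has order zero and $\partial_t\mu$ has order one. Lemma 10 gives
$$\partial_t(w\mu)=-\operatorname{div}(bw\mu).$$
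If either factor has compact support, $\int w_t\mu_t\,dx$ is therefore constant.

If $w_0=0$, take $\mu$ from (17) with $\mu_0\in C_c$. For fixed $t$, $\mu_t$ ranges over all of $C_c$, so $w_t=0$. If instead $\mu_0=0$, take $w_t=w_0\circ\psi_t$ with $w_0\in C^1_c$. Then $w_t$ ranges over all of $C_c^1$, so $\mu_t=0$.

For general $c$ as in part 2, let $u\in\mathcal C^1$ solve (T) with $u_0=0$. The positive function $z_t=e^{L_t[c]}\circ\psi_t$ lies in $\mathcal C^1$ and solves (T) with potential $-c$. By Lemma 10, $uz$ solves (T) with zero potential. Hence $u=0$.

*Part 4.* By (12) and (15),
$$\sup_y\int_0^1\frac{|b_r(\phi_r(y))|}{1+|\phi_r(y)|}\,dr<\infty.$$
This gives the stated integrability. It also lets us integrate the chain rule along trajectories against $\mu_0$, which shows that $(\phi_t)_\#\mu_0$ solves (C).

For uniqueness we use the superposition principle [AC, Theorem 3.4]. It states that a narrowly continuous family of finite nonnegative measures solving the continuity equation, with $\iint|b|(1+|x|)^{-1}d\mu_tdt<\infty$, is the family of time marginals of a measure on absolutely continuous integral curves of $b$. By Theorem 1 there is exactly one such curve from each point. ∎

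## 6. Proof of Theorem 3

### 6.1 The case $\frac{Hd}p+\frac1q>1-H$

This is a variant of the example in [GGe]. Choose $\beta\in(0,H)$ with $\beta(1+d/p)+1/q>1$. Take $g\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ equal to $\pm\beta e_1$ on the ball of radius $1/2$ about $\pm e_1$, and set
$$b_t(x)=t^{\beta-1}g(t^{-\beta}x).$$
Then $\|b_t\|_p=Ct^{\beta-1+\beta d/p}\in L^q(0,1)$.

Both paths $\pm t^\beta e_1+B_t$ solve (E) up to the stopping time $\inf\{t>0:|B_t|>t^\beta/2\}$, which is almost surely positive. Continue them by the classical flow. They remain distinct because $b$ is Lipschitz in space away from $t=0$.

### 6.2 A sparse random drift

Now suppose $\frac{Hd}p+\frac1q\le1-H<\Theta$. Then $Hd<1$ and $\frac1{2H}+\frac d2-\frac dp<1$. Choose $\beta<H$ close to $H$, and then $0<\gamma<\vartheta<1$, so that
$$\gamma\ge\frac1{2\beta}+\frac d2-\frac dp,\qquad\gamma+\frac1{2\beta}-\frac d2>1.$$
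Define
$$t_k=2^{-k},\quad\ell_k=e^{-\vartheta^{-k}},\quad\tau_k=\ell_k^{1/\beta},\quad\lambda_k=\ell_k^{\gamma+\frac1{2\beta}-\frac d2},\quad N_k=\lfloor2^{-k}/\tau_k\rfloor.$$
We consider only $k\ge k_0$, with $k_0$ large. Then
$$\ell_{k-1}=\ell_k^\vartheta,\qquad\frac{\lambda_k}{\ell_k}\to0,\qquad\frac{\lambda_k}{\tau_k}\le\ell_k^{-d/p},\qquad N_k\lambda_k^2\ell_k^d\asymp2^{-k}\ell_k^{2\gamma}.\tag{18}$$

If $d\ge2$, let $v_k$ alternate between $e_1$ and $e_2$. If $d=1$, let $v_k=1$. Fix a smooth $g:\mathbb R^d\to[0,1]$ equal to $1$ for $|x|\le3$ and to $0$ for $|x|\ge4$.

For $k>k_0$, call $[t_k,t_{k-1}]$ *stage $k$*, and place in it $N_k$ consecutive *slots* of length $\tau_k$. Let $\xi=(\xi_{k,j})$ be independent uniform points of $[0,1)^d$, independent of $B$. On slot $j$ of stage $k$, set
$$\hat b_t(x)=\frac{\lambda_k}{\tau_k}\sum_{z\in\mathbb Z^d}g\Big(\frac{x-\xi_{k,j}-z}{\ell_k}\Big)v_k.$$
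Set $\hat b=0$ at all other times. Our drift will be $b_t(x)=g(x)\hat b_t(x)$ for a suitable fixed $\xi$. By (18), $b\in L^\infty_tL^p_x$ for every $\xi$.

Let
$$\sigma=\sup\{t\le1:|B_r-B_s|\le|r-s|^\beta\text{ for all }r,s\le t\}.$$
The Hölder norms of $B$ of order in $(\beta,H)$ are integrable, so $\sum_k\mathbb P(\sigma<t_k)<\infty$.

Condition on $B$ and consider a stage with $t_{k-1}\le\sigma$. On each slot, $B$ oscillates by at most $\ell_k$. A particle that begins slot $j$ at $x$ receives from $\hat b$ a displacement $D_j(x-\xi_{k,j})v_k$. The function $D_j$ is smooth, periodic, independent of $\xi$, and satisfies
$$0\le D_j\le\lambda_k,\qquad D_j(y)=\begin{cases}\lambda_k&\text{if }\operatorname{dist}(y,\mathbb Z^d)\le\ell_k,\\0&\text{if }\operatorname{dist}(y,\mathbb Z^d)\ge5\ell_k.\end{cases}\tag{19}$$
Indeed, in the first case the particle stays within $2\ell_k+\lambda_k\le3\ell_k$ of the center of a bump. In the second it never enters a bump.

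We use the following consequence of the Berry–Esseen theorem. If $S$ is a sum of independent variables bounded by $\lambda$ in absolute value, then for every interval $I$,
$$\mathbb P(S\in I)\lesssim\frac{|I|+\lambda}{\sqrt{\operatorname{Var}S}}.\tag{20}$$

### 6.3 Nonuniqueness for $d\ge2$

Let $X^n,Y^n$ solve (E) with $s=0$ and drift $1_{\{t>t_n\}}\hat b$, starting from $0$ and $11\ell_nv_{n+1}$. Put $Z^n=Y^n-X^n$. For $k_0\le k\le n$, define
$$G^n_k=\{\operatorname{dist}(Z^n_{t_k}\cdot v_{k+1},\mathbb Z)>10\ell_k\}.$$
The event $G^n_n$ always holds.

*Step 1: separation passes to the next scale.* Condition on $B$ and on the stages before time $t_k$. Assume that $t_{k-1}\le\sigma$ and that $G^n_k$ holds.

Since $v_{k+1}\perp v_k$, the coordinate $Z^n\cdot v_{k+1}$ is constant during stage $k$. At the start of each slot, the positions $x,y$ of the two particles are thus more than $10\ell_k$ apart modulo $\mathbb Z^d$. By (19), $D_j(x-\cdot)$ and $D_j(y-\cdot)$ have disjoint supports.

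It follows that the increment $D_j(y-\xi_{k,j})-D_j(x-\xi_{k,j})$ of $Z^n\cdot v_k$ has a symmetric law that does not depend on $(x,y)$. These increments are therefore independent. They are bounded by $\lambda_k$, and by (19) each has variance $\asymp\lambda_k^2\ell_k^d$. By (18), their sum $S$ is centered with variance $\asymp2^{-k}\ell_k^{2\gamma}$.

If $G^n_{k-1}$ fails, then either $|S|>1$ or $S$ lies in one of at most four prescribed intervals of length $20\ell_{k-1}$. By Chebyshev's inequality and (20), the conditional probability of failure is at most
$$\epsilon_k=C\big(\ell_k^{2\gamma}+2^{k/2}\ell_k^{\vartheta-\gamma}\big).$$
Hence, under the joint law of $(\xi,B)$,
$$\mathbb P\big((G^n_m)^c\big)\le\mathbb P(\sigma<t_m)+\sum_{k>m}\epsilon_k.\tag{21}$$
The right side is summable in $m$.

*Step 2: fixing the drift.* Let
$$V^n_k=\int_{t_k}^{t_{k-1}}\big(|\hat b_r(X^n_r)|+|\hat b_r(Y^n_r)|\big)dr.$$
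This is the sum of the displacements during stage $k$. On $\{\sigma\ge t_{k-1}\}$, (18) and (19) give $\mathbb E_\xi V^n_k\lesssim N_k\lambda_k\ell_k^d\le2^{-k}$. Together with (21), this shows that
$$U^n=\sum_{k_0<k\le n}\Big(2^{k/2}V^n_k1_{\{\sigma\ge t_{k-1}\}}+1_{(G^n_k)^c}\Big)$$
satisfies $\sup_n\mathbb E_\xi\mathbb E_BU^n<\infty$. By Fatou's lemma we can fix $\xi$ and a subsequence along which $\mathbb E_BU^n\le C$. From now on the drift is deterministic.

*Step 3: passage to the limit.* On $\{\sigma\ge t_m\}$, the variations of $X^n-B$ and $Y^n-B$ on $[0,t_m]$ are at most $2^{-m/2}U^n$. On $[t_m,1]$ the drift is bounded. So the laws of $(X^n,Y^n)$ are tight in $C([0,1])$, and the total variations of the drift parts are tight.

Let $W'$ be the Brownian motion in the Volterra representation $B_t=\int_0^tK_H(t,r)dW'_r$. Take a limit in law $(W',B,X,Y)$ of $(W',B,X^n,Y^n)$ along a further subsequence. Independence of the future increments of $W'$ from the past of all four processes is preserved in the limit. So $B$ is a fractional Brownian motion with respect to their joint filtration.

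For $0<s<t$, the map $x\mapsto\int_s^t\hat b_r(x_r)dr$ is continuous on path space. Hence $X$ and $Y$ solve the equation with drift $\hat b$ on every $[s,1]$. Their drift parts have finite variation on $[0,1]$, by lower semicontinuity. Letting $s\downarrow0$ shows that both are weak solutions starting from $0$.

By the portmanteau theorem and Fatou's lemma,
$$\sum_{k>k_0}\mathbb P(|X_{t_k}-Y_{t_k}|<10\ell_k)\le C.$$
Thus almost surely $X_{t_k}\ne Y_{t_k}$ for all large $k$. Classical uniqueness away from $t=0$ gives $X_t\ne Y_t$ for all $t>0$.

Finally, follow $X$ and $Y$ until one of them leaves $\{|x|<3\}$, where $b=\hat b$. Then continue both by the classical flow of $b$. This proves part 1.

### 6.4 Failure of the flow for $d=1$

Let $S_k$ be the logarithm of the derivative at $0$ of the solution map of (E), with drift $\hat b$, from time $t_k$ to time $t_{k-1}$. Condition on $B$ and suppose $t_{k-1}\le\sigma$. Then
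$$S_k=\sum_{j\le N_k}\log\big(1+D_j'(y_j)\big),$$
where $y_j$ is the position at the start of slot $j$ minus $\xi_{k,j}$. The $y_j$ are independent and uniform modulo $1$.

Each summand is the integral of $\partial_x\hat b$ along a trajectory over one slot, so it is $O(\lambda_k/\ell_k)$. By (19), $D'_j$ is supported, modulo $1$, in an interval of length $10\ell_k$, and $\int_0^1|D_j'|\ge\lambda_k$. So each summand has mean $O(\lambda_k)$ and, by Cauchy–Schwarz, second moment $\gtrsim\lambda_k^2/\ell_k$. By (18) and (20),
$$\operatorname{Var}_\xi S_k\gtrsim2^{-k}\ell_k^{2\gamma-2},\qquad\mathbb P_\xi(|S_k|\le1)\lesssim2^{k/2}\ell_k^{1-\gamma}.$$
By Borel–Cantelli and Fubini, we can fix $\xi$ so that almost surely $|S_k|>1$ for all large $k$.

Suppose a family of diffeomorphisms $\phi\in\mathcal C^1$ solved (E) with drift $b$. Then $x_k=\phi_{t_k}^{-1}(0)\to0$. For large $k$, the trajectory of $x_k$ stays in $[-3,3]$ during stage $k$, and there $b=\hat b$. Hence
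$$S_k=\log\phi'_{t_{k-1}}(x_k)-\log\phi'_{t_k}(x_k)\to0,$$
a contradiction. This proves part 2. ∎
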